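\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\he}{\hat\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\sW}{\mathsf W}
\newcommand{\sB}{\mathsf B}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Edwards--Wilkinson limit of the $q$-Whittaker particle system]{Edwards--Wilkinson fluctuations of the $q$-Whittaker particle system at logarithmically weak noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $q$-Whittaker particle system, a discrete model of anisotropic $(2+1)$-dimensional growth, started from packed initial data. We prove that along every characteristic of the liquid region its height fluctuations converge, in covariance and as a process, to the stationary additive stochastic heat equation. The size $N$ and the parameter $q$ are scaled jointly, and $1-q$ may be as large as a fixed negative power of $\ln N$. Earlier results concerned linear Gaussian systems, obtained by sending $q\to1$ before $N\to\infty$.
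\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Universality predicts that the large-scale fluctuations of a growing interface depend on its microscopic rule only through a few coefficients. To verify this for a given rule, one has to control its nonlinearity over long times. We do so here for a two-dimensional interface which is far from stationarity and whose noise is logarithmically small.

\subsection{Anisotropic growth in $(2+1)$ dimensions}
Wolf \cite{Wolf} predicted that when the Hessian of the growth speed is indefinite, a two-dimensional interface fluctuates like the additive stochastic heat equation, or Edwards--Wilkinson (EW) equation. Borodin and Ferrari \cite{BF} confirmed the fixed-time part of this prediction for a determinantal model.

For the $q$-deformation of that model, Borodin, Corwin and Ferrari \cite[Corollary 5.31]{BCF} found the space-time EW covariance along characteristics. They take three successive limits. First $q\to1$, which gives linear SDEs. Then time tends to infinity, which simplifies the drift. Only then does the size tend to infinity. Borodin, Corwin and Toninelli \cite{BCT} treated the linear SDEs on the torus. Chen \cite{Chen1,Chen2} proved convergence as a process for both Gaussian systems, and identified the time inversion that also appears below. In all these works the nonlinearity is removed before the large-scale limit is taken. The analysis of the discrete model is left open in \cite[Section 1.1]{BCF}.

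The nonlinearity is known to be marginally relevant. The stationary anisotropic KPZ equation is logarithmically superdiffusive \cite{CET1}. When its squared coupling constant is of order $1/\ln N$, it converges to an EW equation with modified coefficients \cite{CET2}. Superdiffusive limits for related driven systems are proved in \cite{CKM,Mou}. These results concern systems at or near an explicit invariant measure.

\subsection{The $q$-Whittaker particle system}
The state is an interlacing array of integers $\lambda^{(n)}_k$, $1\le k\le n$, all equal to zero at time $\gamma=0$. The particle $\lambda^{(n)}_k$ increases by one at rate
\[
\frac{(1-q^{\lambda^{(n-1)}_{k-1}-\lambda^{(n)}_k})(1-q^{\lambda^{(n)}_k-\lambda^{(n)}_{k+1}+1})}{1-q^{\lambda^{(n)}_k-\lambda^{(n-1)}_k+1}},
\]
where factors involving absent particles are omitted. It pushes along those $\lambda^{(n')}_k$, $n'>n$, which had the same value \cite{BC}. We put $q=e^{-\e}$ and define the height
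\[
x_\tau(a)=\e\lambda^{(n)}_k(\tau/\e),\qquad a=(a_1,a_2)=(k-1,n-k).
\]

The characteristics are the rays $a=\tau z$, with $z$ in the \emph{liquid region}
\[
\cL=\{z\in(0,\infty)^2: z_1<1+2\sqrt{z_2}\}.
\]
For $z\in\cL$, let $(u,w)\in(0,1)^2$ be the unique solution (Lemma \ref{lem:G}) of
\begin{equation}\label{eq:z}
z_1=\frac{u(1+w-2uw)}{1-w},\qquad z_2=\frac{w(1-u)^2}{(1-w)^2},
\end{equation}
and set
\begin{equation}\label{eq:D}
v=\frac{(1-u)(1-uw)}{1-w},\quad (c_1,c_2,c_3)=\Big(\frac{vu}{1-u},\frac{vw}{1-w},\frac{vuw}{1-uw}\Big),\quad
D=\begin{pmatrix}c_1-c_3&c_3\\c_3&c_2-c_3\end{pmatrix}.
\end{equation}
The matrix $D$ is positive definite, with $\det D=v^2uw/(1-uw)$. Let $\mathsf p_t$ be the centered Gaussian density with covariance $tD$, and let $\xi$ be space-time white noise. The stationary solution, modulo constants, of
\[
\partial_tH=\tfrac12D:\nabla^2H+\sqrt v\,\xi
\]
is $H(t,f)=\sqrt v\int_{-\infty}^t\int(\mathsf p_{t-s}*f)(y)\,\xi(ds,dy)$, defined for test functions with $\int f=0$. For $t<0$ and $\eta\in\R^2$ put
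\[
H_N(t,\eta)=\e^{-1/2}\big(x_\tau(a)-\EE x_\tau(a)\big),\qquad \tau=N/|t|,\quad a=\lfloor\tau(z+\eta/\sqrt N)\rfloor,
\]
and $H_N(t,f)=\int H_N(t,\eta)f(\eta)d\eta$. Finally let
\[
\mathcal G_t(\eta)=-\ln\rho-\int_{\rho/2t}^\infty e^{-s}\frac{ds}s,\qquad \rho=\eta\cdot D^{-1}\eta,
\]
where the integral is absent for $t=0$.

\begin{theorem}\label{main}
There is an absolute constant $C_*$ with the following property. Fix $z\in\cL$, and let $N\to\infty$ with $\e=\e(N)$ satisfying
\begin{equation}\label{eq:range}
\exp(-N^{1/C_*})\le\e\le(\ln N)^{-C_*}.
\end{equation}
\begin{enumerate}
\item For $t,s<0$ and distinct $\eta^1,\dots,\eta^4\in\R^2$, the covariance of $H_N(t,\eta^1)-H_N(t,\eta^2)$ and $H_N(s,\eta^3)-H_N(s,\eta^4)$ converges to
\[
\frac1{4\pi}\sqrt{\frac{1-uw}{uw}}\Big(\mathcal G_{|t-s|}(\eta^1-\eta^3)-\mathcal G_{|t-s|}(\eta^1-\eta^4)-\mathcal G_{|t-s|}(\eta^2-\eta^3)+\mathcal G_{|t-s|}(\eta^2-\eta^4)\Big).
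\]
\item For $f_1,\dots,f_m\in C_c^\infty(\R^2)$ with zero integral, the process $t\mapsto(H_N(t,f_j))_{j\le m}$ converges in law to $(H(t,f_j))_{j\le m}$, uniformly on compact subsets of $(-\infty,0)$.
\end{enumerate}
\end{theorem}

Neither preliminary limit of \cite{BCF} is taken, and $\e=N^{-\beta}$ is allowed for every $\beta>0$. The regime of \cite{BCF,Chen2} corresponds formally to the corner $z\to0$ of $\cL$.

The squared coupling constant of the model is of order $\e$. Thus \cite{CET2} suggests that the theorem holds exactly when $\e\ln N\to0$, so that only the exponent in the upper bound of \eqref{eq:range} should be improvable. We do not prove this sharp form, and we obtain nothing for fixed $q$.

The proof has four parts. In Section \ref{sec:lln} we express the law of large numbers through the smallest eigenvalue of a Laguerre ensemble and find its slopes. In Section \ref{sec:conc} we show that all microscopic gradients stay close to these slopes. In Section \ref{sec:ren} we expand the cumulants of the dynamics around a flat interface, to an order growing with $N$, after renormalizing the speed and the characteristic direction. In Section \ref{sec:ew} we use this expansion to follow the interface along all characteristics at once.

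Several tools are adapted from elsewhere. The relations of Lemma \ref{lem:ladder} are ladder relations of the type in \cite{BaC}. The Hamiltonian structure in Proposition \ref{prop:energy} is a $q$-analog of the one in \cite{OC}. Proposition \ref{prop:slope} is an excess decay argument from elliptic regularity theory \cite{Gia}. Section \ref{sec:ren} follows the scheme of Polchinski \cite{Pol}, in which relevant terms are fixed at the largest scale; see \cite{Duch} for its use in subcritical SPDEs.

\section{Notation and background}

\subsection{Conventions}
Put $\sigma=\sqrt\e$, $\Lambda=\ln(N/\e)$, $K=\Lambda^{c_*}$ and $C_*=101c_*$. For large $N$, \eqref{eq:range} gives
\[
\e\le K^{-100},\qquad N\ge K^{100}.
\]
We write $X\lesssim Y$ if $|X|\le CY$, where $C$ may depend on the fixed data, such as test functions and compact subsets of $\cL$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $X\lesssim\Lambda^CY$ with an absolute exponent $C$ that does not depend on $c_*$. We choose $c_*$ so large that each of the finitely many factors $\Lambda^C$ below is at most $K^{1/1000}$.

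A quantity is \emph{negligible} if it is $O(e^{-c\Lambda^2})$ for some $c>0$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Both notions tolerate polynomial factors, meaning fixed powers of $N/\e$.

\emph{Mesh times} are the multiples of $(\e/N)^{10}$ in $[0,N^2]$. Every clock has rate at most $1/(1-q)$. Hence, w.o.p., no height on a level $n\lesssim N^2$ changes by more than $\e\Lambda^2$ between consecutive mesh times.

On $\Z^2$, $\nabla$ and $\nabla^c$ denote forward and central differences, and $B(y,r)$ is a ball. We put $\ell_t=\sqrt{1+t}$ and $\varphi(r)=\min(r,r^2)$.

\subsection{The $q$-Whittaker process}
At time $\gamma$, the first $n$ levels have law
\[
e^{-n\gamma}Q_{\lambda^{(n)}}(\gamma)\prod_{1\le k<m\le n}\binom{\lambda^{(m)}_k-\lambda^{(m)}_{k+1}}{\lambda^{(m)}_k-\lambda^{(m-1)}_k}_q
\]
(see \cite{BC} and \cite[Proposition 2.4]{BCF}), and $|\lambda^{(n)}|$ is Poisson with mean $n\gamma$. By the Pieri rule \cite[Chapter VI]{Mac}, $Q_\lambda(\gamma)$ is a sum over paths from $\varnothing$ to $\lambda$ that add one box at a time, integrated over the ordered jump times in $[0,\gamma]$. A jump from $\mu$ in row $k$ has weight $1-q^{\mu_{k-1}-\mu_k}$, where $\mu_0=\infty$.

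Interlacing means $\nabla x\in\mathsf Q:=(-\infty,0]\times[0,\infty)$. Define
\[
V(s)=\int_0^s\ln(1-e^{-r})dr,\qquad \sW(p)=V(-p_1)+V(p_2)-V(p_2-p_1),\qquad \cE_n(x)=\sum_{a_1+a_2\le n-2}\sW(\nabla x(a)).
\]
Since $\ln(q;q)_m=\e^{-1}V(\e m)+O(\Lambda)$ uniformly in $m$, each $q$-binomial coefficient equals $\exp(-\e^{-1}\sW(\nabla x(a))+O(\Lambda))$ at the corresponding site $a$.

The function $\sW$ is bounded on $\mathsf Q$, with modulus of continuity $O(r\ln(1/r))$. In the variables $(-p_1,p_2)$ its Hessian is
\[
\operatorname{diag}(1/\alpha,1/\beta)-\frac{\one\one^T}{\alpha+\beta+\alpha\beta},\qquad \alpha=e^{-p_1}-1,\quad\beta=e^{p_2}-1,
\]
which is positive definite. Hence $F_p(g)=\sW(p+g)-\sW(p)-\nabla\sW(p)\cdot g$ is convex and nonnegative. It is comparable to $\varphi(|g|)$, uniformly for $p$ in compact subsets of the interior of $\mathsf Q$.

\subsection{The linearized dynamics}
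In the time $\tau$, the height at an interior site $a$ jumps by $\e$ at rate $\e^{-1}R_a(\tilde x)$, where $\tilde x(b)=x(b)+\e b_2$ and
\[
R_a(x)=\frac{(1-e^{x(a)-x(a-e_1)})(1-e^{x(a+e_1-e_2)-x(a)})}{1-e^{x(a-e_2)-x(a)}}.
\]
On the plane of slope $p=(\ln u,-\ln w)$ we have $R=v(p)$ as in \eqref{eq:D}, and $z(p):=-\nabla v(p)$ is given by \eqref{eq:z}. The linearization of $R$ there is
\[
A_ph(a)=c_1(h(a-e_1)-h(a))+c_2(h(a-e_2)-h(a))-c_3(h(a+e_1-e_2)-h(a)).
\]
For $|\kappa|\le1$ put $G_t=\exp t(A_p+\kappa\cdot\nabla^c)$.

\begin{lemma}\label{lem:G}
The map $p\mapsto z(p)$ is a diffeomorphism from the interior of $\mathsf Q$ onto $\cL$, whose inverse we denote by $p(z)$. In particular $B=\nabla^2v$ is invertible. Moreover, with $y=b-a+t(z(p)-\kappa)$, locally uniformly in $p$ and for $i\le2$,
\[
|\nabla^iG_t(a,b)|\lesssim\ell_t^{-2-i}e^{-2|y|/\ell_t},\qquad |G_t(a,b)-\mathsf p_t(y)|\lesssim t^{-3/2}e^{-2|y|/\ell_t}\quad(t\ge1).
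\]
\end{lemma}

\begin{proof}
With $s=\sqrt{z_2}$, \eqref{eq:z} is equivalent to
\begin{equation}\label{eq:par}
u=1-s(w^{-1/2}-w^{1/2}),\qquad z_1=u(1+2s\sqrt w).
\end{equation}
For fixed $s$, the value $z_1$ increases with $w$, with positive derivative, from $0$ to $1+2s$. This proves the first claim.

The symbol of $A_p+\kappa\cdot\nabla^c$ is $-\mathrm i(z(p)-\kappa)\cdot k-\frac12k\cdot Dk+O(|k|^3)$. Its real part is
\[
-c_1(1-\cos k_1)-c_2(1-\cos k_2)+c_3(1-\cos(k_1-k_2)).
\]
As observed in \cite{BCT}, this is at most $-c|k|^2$ on $[-\pi,\pi]^2$. Indeed, $1/c_3>1/c_1+1/c_2$, so the triangle and Cauchy--Schwarz inequalities apply to $|e^{\mathrm ik_1}-e^{\mathrm ik_2}|^2$. The bounds follow by Fourier inversion, after shifting the contour by $2/\ell_t$ in the imaginary direction.
\end{proof}

\section{Law of large numbers in the bulk}\label{sec:lln}

Let $\bar x_\tau(a)=\bar x^{(n)}_k(\tau)$ be the limit of $x_\tau(a)$ as $\e\to0$ with $a,\tau$ fixed. By \cite[Proposition 3.1 and Corollary 3.5]{BCF}, it solves $\partial_\tau\bar x(a)=R_a(\bar x)$ with $\bar x_0=0$, and
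\begin{equation}\label{eq:BCF}
e^{-(\bar x^{(n)}_n+\dots+\bar x^{(n)}_{n-r+1})}=\mathrm{const}\oint\!\cdots\!\oint\prod_{i<j}(\zeta_i-\zeta_j)^2\prod_{i=1}^r\frac{e^{-\tau\zeta_i}d\zeta_i}{\zeta_i^r(1-\zeta_i)^n}.
\end{equation}
The contours are small circles around $1$, and the constant does not depend on $\tau$.

\subsection{Determinant formulas}
Let $\varpi(y)=y^\alpha e^{-y}$ and $Z_r(\alpha)=\det[\int_\tau^\infty y^{i+j}\varpi(y)dy]_{0\le i,j<r}$.

\begin{lemma}\label{lem:lag}
The quantity \eqref{eq:BCF} equals $Z_r(n-r)$ divided by its value at $\tau=0$. That is, it is the probability that the smallest eigenvalue of an $r\times n$ complex Wishart matrix exceeds $\tau$.
\end{lemma}

\begin{proof}
Let $\alpha=n-r$. Expand the two Vandermonde factors in the bases $\zeta^{r-1-i}$ and $(1-\zeta)^{r-1-j}$. Up to a constant, this gives $\det[\oint e^{-\tau\zeta}\zeta^{-1-i}(1-\zeta)^{-1-\alpha-j}d\zeta]$. Insert $e^{-\tau\zeta}\zeta^{-1-i}=\int_\tau^\infty(y-\tau)^ie^{-y\zeta}dy/i!$ and take the residue at $1$. The entries become constant multiples of $\int_\tau^\infty(y-\tau)^iy^j\varpi(y)dy$. The overall constant is fixed by $\bar x_0=0$.
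\end{proof}

In particular $\bar x^{(n)}_k$ is analytic in $\tau$, and $\bar x^{(n)}_k\sim c\tau^k$ as $\tau\to0$, with $c>0$.

Let $\pi_r$ be the orthonormal polynomials for $\varpi$ on $(\tau,\infty)$, so that $y\pi_r=\mathsf a_{r+1}\pi_{r+1}+\mathsf b_r\pi_r+\mathsf a_r\pi_{r-1}$. Put $g_r=|\pi_r(\tau)|\sqrt{\varpi(\tau)}>0$. For $a=(\alpha,r)$ define
\[
u_r=u(a)=e^{\bar x(a)-\bar x(a-e_1)},\qquad w_r=w(a)=e^{\bar x(a-e_2)-\bar x(a)},\qquad s_r=ru_rw_r,
\]
with $u=0$ if $\alpha=0$.

\begin{lemma}\label{lem:ladder}
We have
\begin{equation}\label{eq:lad}
u_r=1-g_r^2,\quad \mathsf b_r-\tau=2r+1+\alpha-\tau u_r,\quad r-s_r=\mathsf a_rg_rg_{r-1},\quad s_r(s_r+\alpha)=\mathsf a_r^2u_ru_{r-1},
\end{equation}
and
\begin{equation}\label{eq:dw}
\partial_\tau\ln w(a)=u(a)-u(a+e_1-e_2).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lem:lag} gives $e^{-\bar x(a)}=Z_{r+1}(\alpha)/(r!\,\alpha!\,Z_r(\alpha+1))$. The monic orthogonal polynomial $P_r$ has squared norm $\mathsf h_r(\alpha)=Z_{r+1}(\alpha)/Z_r(\alpha)$. Its determinant formula gives
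\[
|P_r(0)|=Z_r(\alpha+1)/Z_r(\alpha),\qquad \Big|\int P_ry^{-1}\varpi\Big|=Z_{r+1}(\alpha-1)/Z_r(\alpha).
\]
With $d_r=\alpha\int\pi_ry^{-1}\varpi$, it follows that
\[
u_r=\pi_r(0)d_r=\alpha\int\frac{\pi_r^2\varpi}y,\qquad rw_r=\frac{\mathsf h_r(\alpha)}{\mathsf h_{r-1}(\alpha+1)}=-\mathsf a_r\frac{\pi_{r-1}(0)}{\pi_r(0)},
\]
and hence $s_r=-\mathsf a_r\pi_{r-1}(0)d_r=-\alpha\mathsf a_r\int\pi_r\pi_{r-1}y^{-1}\varpi$.

Integrating $(\pi_r^2\varpi)'$, $(y\pi_r^2\varpi)'$ and $(\pi_r\pi_{r-1}\varpi)'$ over $(\tau,\infty)$ gives the first three relations in \eqref{eq:lad}. The Christoffel--Darboux formula gives $\mathsf a_r(\pi_{r-1}(0)d_r-\pi_r(0)d_{r-1})=\alpha$, whence the fourth. Finally $\partial_\tau\ln\mathsf h_r=-g_r^2=u_r-1$, which gives \eqref{eq:dw}.
\end{proof}

So $u<1$ for $\tau>0$, and then $w<1$ by the differential equation. Thus $\bar x$ interlaces strictly.

\subsection{Asymptotics of the slopes}

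\begin{proposition}\label{prop:lln}
As $\tau\to\infty$, $\nabla\bar x_\tau(a)=p(a/\tau)+O(1/\tau)$, uniformly for $a/\tau$ in compact subsets of $\cL$.
\end{proposition}

\begin{proof}
The three-term recurrence at $y=\tau$ reads
\begin{equation}\label{eq:rec}
\mathsf a_{r+1}g_{r+1}+\mathsf a_rg_{r-1}=(\mathsf b_r-\tau)g_r.
\end{equation}
By \eqref{eq:lad}, $\mathsf a_r\ge\max(s_r,r-s_r)\ge r/2$. Hence $g_{r\pm1}\lesssim g_r$.

We first show that $g_r$ is bounded away from zero. Otherwise $g_r\to0$ along a sequence with $a/\tau\to z\in\cL$. Then $g_{r+j}\to0$ for each fixed $j$. Since $\mathsf a_r^2\le(\mathsf b_r-\tau)(\mathsf b_{r-1}-\tau)\lesssim\tau^2$, the relations \eqref{eq:lad} give $\mathsf a_{r+j}/\tau\to\sqrt{z_2(z_1+z_2)}$. A subsequential limit of $g_{r+j}/g_r$ is then a positive solution, on all of $\Z$, of
\[
\sqrt{z_2(z_1+z_2)}\,(\gamma_{j+1}+\gamma_{j-1})=(z_1+2z_2-1)\gamma_j.
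\]
This requires $z_1+2z_2-1\ge2\sqrt{z_2(z_1+z_2)}$, which contradicts $z\in\cL$.

Next let $Y(z;u,u')\in(0,z_2]$ solve
\[
(z_2-Y)(z_1+z_2-Y)(1-u)(1-u')=Y^2uu'.
\]
For $u,u'\in[0,1)$ it is smooth, and nonincreasing in $u'$. By \eqref{eq:lad}, $(r-s_r)/\tau=Y(z;u_r,u_{r-1})$, where $z=a/\tau$. Put $m=z_1+2z_2$. Multiplying \eqref{eq:rec} by $g_r/\tau$ gives
\begin{equation}\label{eq:Y}
Y(z;u_r,u_{r-1})+Y(z;u_r,u_{r+1})=(m-u_r)(1-u_r)+O(1/\tau).
\end{equation}

Consider $\Phi(u)=2Y(z;u,u)-(m-u)(1-u)$ on $[0,1)$. It is positive for $u\ge m$. Writing $Y=(1-u)A$, the equation for $Y$ becomes $m=2A(1-u)+\sqrt{z_1^2+4A^2u^2}$. Comparing $A$ with $(m-u)/2$ shows that, for $u<m$, $\Phi$ is a positive smooth multiple of $u^2(2m+1-2u)-z_1^2$. This cubic is unimodal on $(0,\infty)$ and negative at $0$. It is positive at $\min(m,1)$ because $z\in\cL$. So $\Phi$ has a single zero $u_*(z)$, which is simple, and there it passes from negative to positive values. By \eqref{eq:par}, this zero is the solution $u$ of \eqref{eq:z}, and $z_2-Y=z_2uw$ at it.

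Fix $r_0$, and maximize $u_r-u_*(a/\tau)-C(r-r_0)^2/\tau^2$ over $|r-r_0|\le c\tau$. For large $C$ the maximum is interior. There $u_{r\pm1}\le u_r+O(1/\tau)$, so \eqref{eq:Y} gives $\Phi(u_r)\le O(1/\tau)$, and thus $u_r\le u_*+O(1/\tau)$. The same bound then holds at $r_0$. The lower bound is symmetric. Finally $w_r=s_r/(ru_r)=w+O(1/\tau)$.
\end{proof}

\section{Concentration of the gradients}\label{sec:conc}

\subsection{An energy estimate}

\begin{proposition}\label{prop:energy}
Let $\mathsf K\subset\cL$ be compact and $\tau\in[K,N^2]$. Then, w.o.p.,
\[
\sum_{a\in\tau\mathsf K}\varphi(|\nabla x_\tau(a)-\nabla\bar x_\tau(a)|)\prec\e\tau^2.
\]
\end{proposition}

\begin{proof}
Write $X,Y$ for the rows on levels $m$ and $m-1$. Put $I_m(X,Y)=\cE_m-\cE_{m-1}$ and
\[
\mathcal H_m(X,\theta)=\sum_{k=1}^me^{\theta_k}(1-e^{X_k-X_{k-1}}),\qquad X_0=\infty.
\]
Let $\alpha_k=e^{Y_k-X_k}$ and $\beta_k=e^{X_{k+1}-Y_k}$, with $\alpha_m=\beta_0=0$. The $k$th term of $\mathcal H_m(X,-\partial_XI_m)$ is the rate
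\[
R^{(m)}_k=(1-\beta_{k-1})(1-\alpha_k\beta_k)/(1-\alpha_k).
\]
The $k$th term of $\mathcal H_{m-1}(Y,\partial_YI_m)$ is
\[
(1-\beta_k)(1-\alpha_k\beta_{k-1})/(1-\alpha_k)=R^{(m)}_k+\beta_{k-1}-\beta_k.
\]
Summing over $k$, we get, identically in $X$ and $Y$,
\begin{equation}\label{eq:back}
\mathcal H_m(X,-\partial_XI_m)=1+\mathcal H_{m-1}(Y,\partial_YI_m).
\end{equation}

Along $\bar x$ we have $\dot X_k=R^{(m)}_k$, and \eqref{eq:dw} says that $\dot Y_k=R^{(m)}_k+\beta_{k-1}-\beta_k$. Also $\dot Y_k=R^{(m-1)}_k$. Hence $\partial_Y(I_m+I_{m-1})=0$. In other words, $\bar x$ is a critical point of $\cE_n$ in all rows below the top one. Let $\bar X$ be its row $n$, and $\theta=-\partial_XI_n(\bar x)$. Then \eqref{eq:back} gives $\mathcal H_n(\bar X,\theta)=n$. Differentiating \eqref{eq:back} in $X$ gives $\dot\theta=-\partial_X\mathcal H_n(\bar X,\theta)$. The function $\theta$ is smooth up to $\tau=0$, because $e^{\theta_k}=\dot{\bar X}_k/(1-e^{\bar X_k-\bar X_{k-1}})$ and $\bar X_k\sim c\tau^k$.

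Consider the auxiliary process $X(s)$, started at $0$, whose $k$th coordinate jumps by $\e$ at rate $\e^{-1}e^{\theta_k(s)}(1-e^{X_k-X_{k-1}})$. Compare its path density with the path formula for $Q_\lambda$, and sum by parts. This gives
\[
Q_\lambda(\tau/\e)=\EE\Big[\one_{X(\tau)=\e\lambda}\exp\e^{-1}\Big(-\theta(\tau)\cdot X(\tau)+\int_0^\tau\big(\mathcal H_n(X,\theta)+\dot\theta\cdot X\big)ds\Big)\Big].
\]
The integrand is concave in $X$ and stationary at $\bar X$, so it is at most $n+\dot\theta\cdot\bar X$. Moreover $\frac d{ds}\cE_n(\bar x)=-\theta\cdot\dot{\bar X}$. Therefore every array $x$ with top row $\e\lambda$ satisfies
\[
\e\ln Q_\lambda(\tau/\e)\le n\tau+\cE_n(\bar x)+\nabla\cE_n(\bar x)\cdot(x-\bar x).
\]
Its probability is thus at most
\[
\exp\Big(-\e^{-1}\sum_{a_1+a_2\le n-2}F_{\nabla\bar x(a)}\big(\nabla x(a)-\nabla\bar x(a)\big)+O(n^2\Lambda)\Big).
\]
Take $n=\lceil C\tau\rceil$. W.o.p.\ $|\lambda^{(n)}|\le2n\tau/\e$, which leaves $e^{O(n^2\Lambda)}$ arrays. So the sum is at most $\e\Lambda^2n^2$ w.o.p. Its terms are nonnegative, and by Proposition \ref{prop:lln} those with $a\in\tau\mathsf K$ are comparable to $\varphi(|\nabla x-\nabla\bar x|)$.
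\end{proof}

\subsection{A pointwise estimate}

\begin{proposition}\label{prop:slope}
Let $\mathsf K\subset\cL$ be compact. Then, w.o.p., for all $\tau\in[K,N^2]$ and $a\in\tau\mathsf K$,
\begin{equation}\label{eq:S}
|\nabla x_\tau(a)-p(a/\tau)|\lesssim\e^{1/12}+1/\tau.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat one mesh time. Put $E=\e^{1/3}$ and $L=E^{-1/100}$. Let $\sB_\ell$ be the square of side $\ell$ centered at $a$, and let $\operatorname{Exc}(\ell,p)$ be the average of $\varphi(|\nabla x-p|)$ over $\sB_\ell$.

\emph{Step 1: almost minimality.} W.o.p.\ the following holds for all squares $\sB_\ell$ near $\tau\mathsf K$. If a real array $x'$ on $\sB_\ell$ has gradients in $\mathsf Q$, and $|x'-x|\le\e^2$ on the two outermost layers, then
\begin{equation}\label{eq:AM}
\sum_{\sB_\ell}F_p(\nabla x-p)\le\sum_{\sB_\ell}F_p(\nabla x'-p)+C\e\Lambda^2\ell^2.
\end{equation}
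To see this, round $x'$ to the nearest multiples of $\e$. This preserves interlacing, restores the boundary values of $x$, and changes the energy by $O(\e\Lambda\ell^2)$. The linear part of $F_p$ contributes only boundary terms. So, given the outside of the square, an array violating \eqref{eq:AM} has probability at most $e^{-\Lambda^2\ell^2}$. W.o.p.\ only $e^{O(\Lambda\ell^2)}$ arrays are relevant, and a union bound proves the claim.

We will deduce that, for $\ell\ge E^{-1/4}$,
\begin{equation}\label{eq:decay}
\operatorname{Exc}(\ell,p)\lesssim E\quad\Longrightarrow\quad\operatorname{Exc}(\ell/2L,p')\le E\ \text{ for some $p'$ with }|p'-p|\lesssim\sqrt E.
\end{equation}
Let $h(b)=x(b)-p\cdot b-\mathrm{const}$ have mean zero on $\sB_\ell$, and let $g=\nabla h$. The average of $|g|$ is $\lesssim\sqrt E$. By the Sobolev--Poincar\'e inequality, $\sum h^2\lesssim\ell^4E$. Since $x$ is monotone in each coordinate, a large value $|h(b)|=\mathsf m$ forces $|h|\ge\mathsf m/2$ on an adjacent square of side $c\mathsf m$. Hence $|h|\lesssim\ell E^{1/4}$ on $\sB_{\ell/2}$.

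\emph{Step 2: $h$ is almost harmonic.} Let $\zeta$ be supported well inside $\sB_{\ell/4}$, with $|\nabla\zeta|\le1$. On $\sB_{\ell/2}$ use the competitor
\[
x'=x-\psi h\pm E^{3/4}\zeta,\qquad\psi=E^{1/2}\exp(-\Lambda^2\operatorname{dist}(\cdot,\sB_{\ell/4})/\ell).
\]
Then $\nabla x'-p=(1-\psi)g+\psi e$, where $e=\pm E^{1/4}\nabla\zeta+O(\Lambda^2|h|/\ell)$ is small. So $\nabla x'\in\mathsf Q$ by convexity. Where $|g|\le c$ we expand $F_p$ by Taylor's formula. At the other $O(E\ell^2)$ sites, convexity gives $F_p(\nabla x'-p)\le F_p(g)+C\psi$. With $\mathsf H=\nabla^2\sW(p)$, \eqref{eq:AM} yields $\pm E^{3/4}\sum\nabla\zeta\cdot\mathsf Hg\ge-O_\prec(E^{3/2}\ell^2)$. Thus
\begin{equation}\label{eq:weak}
\sum\nabla\zeta\cdot\mathsf H\nabla h\prec\ell^2E^{3/4}\|\nabla\zeta\|_\infty.
\end{equation}

\emph{Step 3: $h$ is almost affine.} Put $m=\ell/L$ and $m'=\ell/L^3$. Let $\chi_r$ be a smooth mollifier supported in $B(0,r/20)$ and radial for the operator $\operatorname{div}\mathsf H\nabla$. Extend $h$ to be constant on unit cells. We have $\chi_{m'}-\chi_\ell=\operatorname{div}\mathsf H\nabla\zeta$, where $\zeta$ is supported in $B(0,\ell/20)$, $|\nabla\zeta|\lesssim1/m'$ and $|\nabla^3\zeta|\lesssim m'^{-3}$. Apply \eqref{eq:weak} to translates of $\zeta$. On $\sB_m$ we get
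\[
\chi_{m'}*h-\chi_\ell*h\prec\ell L^3E^{3/4}+L^9\sqrt E,
\]
the last term being the discretization error. The function $\chi_\ell*h$ has gradient $O(\sqrt E)$ and Hessian $O(\sqrt E/\ell)$. Let $l$ be its tangent plane at $a$.

Next, $|h-\chi_{m'}*h|(b)\lesssim\sum_{|y|\lesssim m'}|g(b+y)|/(1+|y|)$. Split $g$ at the value $1$ and apply Young's inequality to each part. The $\ell^2(\sB_m)$ norm of $h-\chi_{m'}*h$ is then $\prec m'\ell\sqrt E+\ell^2E$. Since $L^{11}\le E^{-1/4}\le\ell$, these bounds combine to
\[
\sum_{\sB_m}(h-l)^2\prec m^4E/L^2.
\]

\emph{Step 4: decay.} Put $p'=p+\nabla l$. On $\sB_m$ use the competitor $x-\psi(h-l)$, now with $\psi=\frac12\exp(-\Lambda^2\operatorname{dist}(\cdot,\sB_{m/2})/m)$. It is admissible as in Step 2, because $\Lambda^2LE^{1/4}$ is small. Convexity and \eqref{eq:AM} give
\[
\sum\psi F_{p'}(\nabla x-p')\prec m^{-2}\sum(h-l)^2+\e m^2.
\]
So $\operatorname{Exc}(m/2,p')\prec E/L^2$, which proves \eqref{eq:decay}.

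If $\tau\le E^{-3/4}$, then \eqref{eq:S} follows directly from Propositions \ref{prop:lln} and \ref{prop:energy}. Otherwise they give $\operatorname{Exc}(\tau\sqrt E,p(a/\tau))\lesssim E$. Iterate \eqref{eq:decay} until $\ell<E^{-1/4}$. The slope moves by $O(\Lambda\sqrt E)$ in total, and in the last square $|\nabla x(a)-p|\lesssim\ell\sqrt E\le E^{1/4}=\e^{1/12}$.
\end{proof}

\section{Renormalized expansion around a flat interface}\label{sec:ren}

Fix $p$ in a compact subset of the interior of $\mathsf Q$, and $|\kappa|\le1$. Put $z=z(p)-\kappa$, and let $R^p_b(h)$ be $R_b$ evaluated at $a\mapsto p\cdot a+h(a)$.

\subsection{Formal cumulants}
Let $\he$ be a formal variable. Let $\hat\nu=\sum_{j\ge1}\nu_j\he^j$ and $\hat\kappa=\sum_{j\ge1}\kappa_j\he^j$ be counterterms, chosen below. We define a formal power series $\cW_t(J,h)$, in $\he$ and in $J,h\in\R^{\Z^2}$, by $\cW_0=\langle J,h\rangle$ and
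\begin{equation}\label{eq:HJ}
\partial_t\cW=\sum_b\Big\{\he^{-1}R^p_b(h)\big(e^{\cW(J,h+\he\one_b)-\cW(J,h)}-1\big)-\big[v+\hat\nu+(\hat\kappa-\kappa)\cdot\nabla^ch(b)\big]\partial_{h(b)}\cW\Big\}.
\end{equation}
For $\he=\e$ and $\hat\kappa=\kappa$, this is the backward equation for $\ln\EE_he^{\langle J,h_t\rangle}$, where $h_t$ is the deviation of $\tilde x$ from a plane rising at speed $v+\hat\nu$.

Write $\cW_t=\langle J,G_th\rangle+U_t$. Give a monomial $\he^jJ^mh^k$ the \emph{degree} $n=3j+k-m$. Equation \eqref{eq:HJ} is triangular in the degree. It determines translation invariant symmetric kernels $U^{j,m,k}_t(a_1,\dots,a_m;b_1,\dots,b_k)$, which decay superexponentially for fixed $t$. We call the $a_i$ \emph{outputs}, the $b_i$ \emph{inputs}, and all of them \emph{legs}.

Rescaling $J$ and $\cW$ by $\he$ shows that $1\le m\le j+1$. Hence every term of $U$ has degree $n\ge1$ and at most $3n$ legs. Since $U_t$ is unchanged by adding a constant to $h$, each kernel has zero sum in each input.

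At short times $U_t=t(\mathcal V-\langle J,\hat\nu+\hat\kappa\cdot\nabla^ch\rangle)+O(t^2)$ in each degree, where
\[
\mathcal V=\sum_b\big[\he^{-1}R^p_b(h)(e^{\he J_b}-1)-J_b(v+A_ph(b))\big].
\]
The series $\mathcal V$ has no terms with $m=1$ and $k\le1$.

For a kernel $\mathsf k$ describing a time interval of length $t'$, let $\mathsf d$ be the diameter of the set $\{a_i-t'z\}\cup\{b_i\}$, and put
\[
|\mathsf k|_t=\sup_{a_1,\dots,a_m}\sum_{b_1,\dots,b_k}|\mathsf k(a;b)|\,e^{\mathsf d/(\Lambda\ell_t)}.
\]
Let $M=3\lceil\Lambda^2\rceil$.

\begin{proposition}\label{prop:RG}
There are $\nu_j,\kappa_j$ for $j\le M/3$, continuous in $(p,\kappa)$ and bounded by $\Lambda^{180j}$, such that $|U^{j,m,k}_t|_t\le\Lambda^{60n}$ for all $t\le N^2$ and all degrees $n\le M$.
\end{proposition}

\begin{proof}
The \emph{affine part} of a series consists of its term with $m=1$, $k=0$, and of the first moment $\sum_b\mathsf k(a;b)(b-a)$ of its term with $m=k=1$. A counterterm of degree $n$ enters $U_t$ in degree $n$ only through $-t\nu_j$ or $-t\kappa_j\cdot\nabla^cG_t$. We may therefore choose the counterterms recursively so that the affine part of $U_{N^2}$ vanishes. This choice is continuous in $(p,\kappa)$.

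\emph{Step 1: the norm.} Let $\mathfrak g(s)=|G_s|_s$. By Lemma \ref{lem:G},
\[
\ln\mathfrak g(s)\lesssim\vartheta(s):=\min(s,s^{-1/2})+\min(s,1)/\Lambda.
\]
Put $r_t=\exp(C\int_t^{N^2}\vartheta(s)ds/s)$, with $C$ large. Then $1\le r_t\lesssim1$, and
\begin{equation}\label{eq:r}
r_T\,\mathfrak g(s)\,\mathfrak g(s')\le r_t\qquad\text{for }2t\le T\text{ and }s,s'\in\{0\}\cup[t,T].
\end{equation}
With $\rho=\Lambda^{-20}$, define
\[
\|U\|_t=\sum_{j,m,k}\rho^{7j}(r_t\rho^{-3})^m(r_t\rho^2)^k|U^{j,m,k}|_t,
\]
the sum being over degrees at most $n$. Note that $\|\mathcal V\|_0\lesssim\rho$. We prove by induction on $n\le M$ that
\begin{equation}\label{eq:ind}
\|U_t\|_t\le\mathfrak b\min(t,1)\quad\text{for all }t\le N^2,\qquad\mathfrak b=\Lambda^4\rho.
\end{equation}
Since $7j-3m+2k\le3n$, this gives the claimed bound on the kernels.

\emph{Step 2: composition.} The semigroup property of \eqref{eq:HJ} reads
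\[
e^{U_{s+t}(J,h)}=e^{\langle\partial_I,\partial_y\rangle}e^{U_s(I,h)+U_t(J,y)}\Big|_{I=G_t^*J,\ y=G_sh}.
\]
Thus
\[
U_{s+t}(J,h)=U_s(G_t^*J,h)+U_t(J,G_sh)+S_{s,t}(J,h),
\]
where $S_{s,t}$ is a sum over connected graphs with at least two vertices. The vertices are kernels of $U_s$ and $U_t$. Each edge joins an output of $U_s$ to an input of $U_t$. Degrees add, so the part of $S_{s,t}$ of degree at most $n$ involves only vertices of degree less than $n$.

Let $s\le t$. Before the substitution of $I$ and $y$, the norm $|\cdot|_t$ of a graph is at most the product of the norms of its vertices. Indeed, each edge pairs a supremum with a sum, and diameters are subadditive on connected unions.

We may therefore replace each kernel by its norm, and $I,J,y,h$ by scalars. Let $Z_0$ be the resulting majorant of $U_s+U_t$ in degrees less than $n$. The series $Z_\lambda=\ln(e^{\lambda\partial_I\partial_y}e^{Z_0})$ solves
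\[
\partial_\lambda Z=\partial_I\partial_yZ+\partial_IZ\,\partial_yZ,\qquad\text{and}\qquad\partial_I\partial_yZ_0=0.
\]
Evaluate it, in degrees at most $n$, at the radii defining $\|\cdot\|_t$. A pair of derivatives costs at most $(3M)^2\rho$, which is small. So the value $\mathsf y$ of $Z_\lambda-Z_0$ obeys $\mathsf y'\le9M^2\rho(\mathsf y+(\mathsf y+Z_0)^2)$. By the induction hypothesis, the graph sum has norm at most
\begin{equation}\label{eq:src}
Z_0^2\le4\mathfrak b^2\min(t,1)^2.
\end{equation}
The substitution then costs a factor $\mathfrak g(s)$ or $\mathfrak g(t)$ per leg.

\emph{Step 3: the affine part.} Let $f_k(t)$, $k=0,1$, be the two components of the affine part of $U_t$. We measure them with the weights of $\|\cdot\|$. They involve at most two legs, so \eqref{eq:src} gives, for $s\le t$,
\[
|f_k(s+t)-f_k(s)-f_k(t)|\lesssim\mathfrak b^2\min(t,1)^2(\Lambda\ell_t)^k.
\]
Descend from $f_k(N^2)=0$ through the times $2^{-i}N^2$, and then use binary expansions. This yields
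\begin{equation}\label{eq:aff}
|f_k(t)|\lesssim\Lambda^2\mathfrak b^2\min(t,1)\ell_t^k\qquad\text{for all }t\le N^2.
\end{equation}
Letting $t\to0$ bounds the counterterms.

\emph{Step 4: the remaining terms.} Repeated halving of the time interval gives, up to the counterterms,
\begin{equation}\label{eq:unroll}
U_T=\int_0^T\mathcal V(G^*_{T-s}J,G_sh)\,ds+\sum_{t=T/2,T/4,\dots}\ \sum_{s=0,2t,\dots,T-2t}S_{t,t}(G^*_{T-2t-s}J,G_sh).
\end{equation}
The term of $U_T$ with $m=1$, $k=0$ is bounded by \eqref{eq:aff}.

From each kernel of $S_{t,t}$ with $m=k=1$, subtract $\mathfrak m\cdot\nabla^cG_{2t}$, where $\mathfrak m$ is its first moment. The remainder has zero sum and zero first moment, and its norm is larger by at most a factor $O(\Lambda)$. Convolutions commute. So the subtracted terms and the counterterm add up to $f_1(T)\cdot\nabla^cG_T$, which has norm $\lesssim\Lambda^2\mathfrak b^2\min(T,1)$.

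For all other kernels, \eqref{eq:r} absorbs the factors $\mathfrak g$ when we pass from $\|\cdot\|_t$ to $\|\cdot\|_T$. If $T\le2$, their total is therefore $\lesssim\rho T+\Lambda\mathfrak b^2T^2$.

If $T>2$, then $\ell_T\ge\sqrt{3/2}\,\ell_t$, so a spare weight $e^{-c\mathsf d/(\Lambda\ell_t)}$ is available. We use it to gain a factor $C\Lambda^2\ell_t^2/\ell_{s'}^2$, with $s'=s$ or $s'=T-2t-s$, as follows.
\begin{itemize}
\item If $m\ge2$, bound the propagator on the second output by its supremum $C\ell_{T-2t-s}^{-2}$. Sum over that output using the spare weight, which costs $C\Lambda^2\ell_t^2$.
\item If $k\ge2$, use the zero sums to replace $G_s$ on two inputs by its increments from a common base point. Each replacement gains $C(1+\mathsf d)/\ell_s$.
\item If $m=k=1$, subtract from $G_s$ its Taylor polynomial of first order. This gains $C(1+\mathsf d)^2/\ell_s^2$.
\end{itemize}
The sum over $s$ of the gains, each capped at $1$, is $\lesssim\Lambda^3\ell_t^2/t$. The same argument with $t=0$ bounds the integral in \eqref{eq:unroll} by $C\Lambda^3\rho$. Using \eqref{eq:src} and summing over $t$, we obtain
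\[
\|U_T\|_T\lesssim\min(T,1)(\Lambda^3\rho+\Lambda^5\mathfrak b^2).
\]
This proves \eqref{eq:ind} for large $N$.
\end{proof}

\subsection{Truncation}
From now on $\cW_t$, $\hat\nu$ and $\hat\kappa$ are truncated at degree $M$ and evaluated at $\he=\e$. Thus $\hat\nu,\hat\kappa\prec\e$. Let $\langle J,\Psi_t(h)\rangle$ be the part of $\cW_t$ that is linear in $J$, and let $\Psi^0_t$ be its part with $j=0$. Put
\[
\mathsf R(a,t)=B(a-tz,\Lambda^5\ell_t),\qquad\mathsf N_t(J)=\sum_{|a-a'|\le\Lambda^5\ell_t}|J_a||J_{a'}|.
\]

\begin{lemma}\label{lem:trunc}
Let $t\le N^2$, and let $J$ be complex with $\iota:=\sigma\|J\|_1\le K$. Suppose that $\|\nabla h\|_\infty\prec K^{-1/2}$, and that $h$ has oscillation $\prec K^{-1/2}$ on $\mathsf R(a,t)$ for each $a\in\operatorname{supp}J$. Then the following hold, up to negligible errors.
\begin{enumerate}
\item $\cW_t$ solves \eqref{eq:HJ}. For $a\in\operatorname{supp}J$,
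\[
\partial_t\Psi^0_t(h)(a)=\sum_bX_b(h)\,\partial_{h(b)}\Psi^0_t(h)(a),\qquad X_b(h)=R^p_b(h)-v+\kappa\cdot\nabla^ch(b).
\]
\item We have
\[
\cW_t-\langle J,\Psi_t(h)\rangle=\frac{\e v}2\int_0^t\langle G_s^*J,G_s^*J\rangle\,ds+O_\prec\big(K^{-1/2}\e\mathsf N_t(J)+K\sigma\iota^2\big),
\]
and the integral is $\prec\mathsf N_t(J)$.
\item For $a\in\operatorname{supp}J$, we have $(\Psi_t-\Psi^0_t)(h)(a)\prec\e$, and the first two derivatives of $\Psi_t(h)(a)$ and $\Psi_t^0(h)(a)$ in $h$ have $\ell^1$ norm $\prec1$.
\item $\cW_t$ and these derivatives depend only on the values of $h$ in the balls $\mathsf R(a,t)$, $a\in\operatorname{supp}J$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each term of $U_t$, subtract from $h$ its value near $a_1-tz$. The part with $\mathsf d>\Lambda^5\ell_t$ contributes at most $e^{-\Lambda^4/2}(N/\e)^{CM}$, which is negligible. This and Lemma \ref{lem:G} give (4). The rest of the term is at most
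\[
\Lambda^{60n}\e^j\|J\|_1^m(\Lambda^CK^{-1/2})^k.
\]
For $m=2$ we may replace $\|J\|_1^2$ by $\mathsf N_t(J)$. Since $m\le j+1$, the sum of these bounds is dominated by a geometric series. The only term with $m=2$, $j=1$, $k=0$ is the integral in (2). This proves (2) and (3). It also gives $\sum_b|\cW_t(J,h+\e\one_b)-\cW_t(J,h)|\prec K\sigma$.

These bounds persist if $(\e,J,h)$ is replaced by $(\zeta^3\e,J/\zeta,\zeta h)$ with complex $|\zeta|\le2$. After this substitution, the right side of \eqref{eq:HJ} is analytic for $0<|\zeta|\le2$ and polynomially bounded on $|\zeta|=2$. By construction, its Laurent expansion up to order $M$ is the left side. Cauchy's estimate bounds the difference at $\zeta=1$ by a polynomial factor times $2^{-M}$, which is negligible. The argument for $\Psi^0$ is the same.
\end{proof}

\section{Edwards--Wilkinson asymptotics}\label{sec:ew}

We now call $z_0$ the direction in Theorem \ref{main}. Choose $\varrho>0$ such that $\overline{B(z_0,3\varrho)}\subset\cL$, and put
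\[
\mu=K^{-4},\qquad s_0=K^{16}.
\]
For $|z-z_0|\le2\varrho$, Brouwer's theorem gives a fixed point $\kappa\prec\e$ of the map $\kappa\mapsto\hat\kappa(p(z+\kappa),\kappa)$. We use Section \ref{sec:ren} with this $\kappa$ and with $p=p(z+\kappa)$. Then $\hat\kappa=\kappa$ and $z(p)-\kappa=z$. The quantities $v,D,B$ are evaluated at $p$. Define
\[
h_\tau(a)=x_\tau(a)+\e a_2-p\cdot a-(v+\hat\nu)\tau,\qquad\bar h_\tau(a)=-\frac{y\cdot B^{-1}y}{2\tau}-\frac{\ln\tau}2\operatorname{tr}(DB^{-1}),\quad y=a-\tau z,
\]
and $g^z_\tau=h_\tau-\bar h_\tau$. The function $\bar h$ solves
\begin{equation}\label{eq:vHJ}
\partial_\tau\bar h=-z\cdot\nabla\bar h+\tfrac12D:\nabla^2\bar h+\tfrac12\nabla\bar h\cdot B\nabla\bar h.
\end{equation}
The linearization of \eqref{eq:vHJ} at $\bar h$ is $\partial_\tau\delta=\frac12D:\nabla^2\delta-(a/\tau)\cdot\nabla\delta$. Its propagator is
\[
P_{\tau,s}(a,b)=\mathsf p_{s(\tau-s)/\tau}(b-sa/\tau),\qquad P_{\tau,\tau}=\mathrm{Id}.
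\]

A \emph{step} is a pair $s<s'$ in $[s_0,N^2]$ with $s/3K\le s'-s\le s/K$. A \emph{grid} is a sequence of steps $\tau_0<\tau_1<\cdots$ with $\tau_0\in[s_0,2s_0]$. It has $O(K\Lambda)$ points. By Poisson summation, on a grid the kernels $P$ are stochastic and compose on $\Z^2$, up to negligible errors.

Let $\mathsf I_\tau=B(\tau z,\Lambda^5\sqrt\tau)$ and $\mathsf T_\tau=B(\tau z,3\Lambda^5\sqrt\tau)$. When $P_{\tau,s}$ acts on a function, we first set that function to zero outside $\mathsf T_s$. For polynomially bounded functions this has a negligible effect on $\mathsf I_\tau$.

\subsection{One step along a characteristic}
For a step $(s,s')$ put $t=s'-s$. Let $\sB$ be the square of side $Cs/K$ centered at $sz$, with $C$ large. Let $h^\sB$ denote $h$ composed with the nearest-point projection onto $\sB$. By Lemma \ref{lem:trunc}(4), the boundary and the exterior of $\sB$ contribute negligibly to everything below.

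\begin{lemma}\label{lem:det}
Let $h$ be polynomially bounded with $\|\nabla h\|_\infty\prec1/K$, and let $g=h-\bar h_s$ have oscillation $\prec\mu$ on $\mathsf T_s$. Then, for $a\in\mathsf I_{s'}$ and polynomially bounded $\delta$, up to negligible errors,
\begin{align}
\Psi_t(h)(a)&=\bar h_{s'}(a)+P_{s',s}g(a)+O_\prec(\mu^2),\label{eq:det1}\\
\Psi_t'(h)[\delta](a)&=P_{s',s}\delta(a)+O_\prec\big(\mu\operatorname{osc}_{\mathsf R(a,t)}\delta\big).\label{eq:det2}
\end{align}
\end{lemma}

\begin{proof}
By shift invariance and Lemma \ref{lem:trunc}(3),(4), we may assume $\|g\|_\infty\prec\mu$ and replace $\Psi$ by $\Psi^0$. For $0\le r\le t$ consider the path $k_r=\bar h_{s+r}+\delta_r$, where
\[
\delta_r=G_rg\quad(r\le\sqrt s),\qquad\delta_r=P_{s+r,s}\,g\quad(r>\sqrt s).
\]
On $\mathsf T_{s+r}$ we have $\nabla\bar h\prec s^{-1/2}$, $\nabla^2\bar h\lesssim1/s$ and $\nabla\delta_r\prec\mu/\ell_r$. So Lemma \ref{lem:trunc} applies to $k_r^\sB$ at time $t-r$. Differentiating $\Psi^0_{t-r}(k^\sB_r)(a)$ in $r$ shows that $k_t(a)-\Psi^0_t(k_0^\sB)(a)$ is $\prec$ the sum of two terms. One is the time integral of $\sup_{\mathsf T_{s+r}}|\partial_rk_r-X(k_r)|$. The other is the jump of $k$ at $r=\sqrt s$.

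For $r\le\sqrt s$, the integrand is $\prec s^{-3/2}+\mu s^{-1/2}\ell_r^{-1}+\mu^2\ell_r^{-2}$. The jump is $\prec\mu s^{-1/4}$ by Lemma \ref{lem:G}. For $r>\sqrt s$ we have $\nabla^i\delta_r\prec\mu r^{-i/2}$. Taylor's formula and \eqref{eq:vHJ} then bound the integrand by $O_\prec(s^{-3/2}+\mu r^{-3/2}+\mu^2/r)$. The total is $\prec s^{-1/2}+\mu s^{-1/4}+\mu^2\lesssim\mu^2$, which proves \eqref{eq:det1}.

For \eqref{eq:det2}, both operators preserve constants and are negligible outside $\mathsf R(a,t)$. So we may assume $\|\delta\|_\infty\le1$. Apply \eqref{eq:det1} to $h$ and to $h+\mu\delta$, and use the bound on $\Psi_t''$.
\end{proof}

The random interface has to be controlled in a whole cone, since otherwise a disturbance could enter the tube $\mathsf T_\tau$ from the side. Put
\[
\cC_\tau=\{a:|a/\tau-z_0|\le\varrho(2-\ln\tau/2\Lambda)\},\qquad\mathcal Z=z_0+N^{-2}\Z^2.
\]
Call a time $\tau\in[s_0,N^2]$ \emph{good} if \eqref{eq:S} holds for $|a/\tau-z_0|\le3\varrho$ and
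\begin{equation}\label{eq:good}
\operatorname{osc}\big(g^z_\tau;B(\tau z,\sqrt\tau)\cap\cC_\tau\big)\le\mu\qquad\text{for all }z\in\mathcal Z\text{ with }\tau z\in\cC_\tau.
\end{equation}
Let $\Theta$ be the infimum of the times that are not good, with $\inf\varnothing=\infty$.

If $\tau z'\in\mathsf T_\tau$, then $g^z_\tau-g^{z'}_\tau$ is a quadratic polynomial with Hessian $\prec(\tau^{-1/2}+\e)/\tau$. So at a good time $g^z_\tau$ is within $O_\prec(\mu)$ of an affine function on each of the sets in \eqref{eq:good} that meets $\mathsf T_\tau$. Neighboring sets overlap in discs of radius $c\sqrt\tau$. Chaining $O(\Lambda^5)$ of them gives
\begin{equation}\label{eq:chain}
\operatorname{osc}(g^z_\tau;\mathsf T_\tau\cap\cC_\tau)\prec\mu.
\end{equation}

\begin{lemma}\label{lem:step}
Let $(s,s')$ be a step, and let $z\in\mathcal Z$ with $s'z\in\cC_{s'}$. Let $J$ be supported in $\mathsf I_{s'}\cap\cC_{s'}$. On $\{\Theta>s\}$ put
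\[
\omega=h_{s'}-\Psi_t(h_s^\sB),\qquad\mathcal Y=\cW_t(J,h^\sB_s)-\langle J,\Psi_t(h_s^\sB)\rangle.
\]
\begin{enumerate}
\item If $J$ is real and $\sigma\|J\|_1\le K$, then $\EE[e^{\langle J,\omega\rangle};\Theta\ge s'\mid\mathcal F_s]\le(1+\text{negligible})\,e^{\mathcal Y}$. In particular, w.o.p., either $\Theta<s'$ or $\omega\prec\sigma$ on $\mathsf I_{s'}\cap\cC_{s'}$.
\item If $J$ is imaginary and $\sigma\|J\|_1\lesssim1$, then $\EE[e^{\langle J,\omega\rangle}\mid\mathcal F_s]-e^{\mathcal Y}$ has $L^1$ norm $\lesssim\PP(\Theta\le s')+\text{negligible}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We check that Lemma \ref{lem:trunc} applies to $h^\sB_\tau$ at time $r=s'-\tau$, for every good $\tau\in[s,s']$. By \eqref{eq:S}, $\nabla h_\tau\lesssim1/K$ on $\sB$. This is enough if $r\le\Lambda^{13}$.

Let $r>\Lambda^{13}$ and $a\in\operatorname{supp}J$. The point $\tau a/s'$ is at distance at least $cr/\Lambda$ from the complement of $\cC_\tau$. It is within $r\Lambda^5/\sqrt{s'}$ of $a-rz$. Hence $\mathsf R(a,r)\subset\mathsf T_\tau\cap\cC_\tau$. By \eqref{eq:chain}, the oscillation of $h_\tau$ on this ball is $\prec\mu+\ell_r/\sqrt s\prec K^{-1/2}$, as required.

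By \eqref{eq:S} there is no pushing near $\sB$ at good times. Since $\hat\kappa=\kappa$, the right side of \eqref{eq:HJ} is, up to a negligible error, $e^{-\cW}$ times the generator of $h$ applied to $e^\cW$. By Dynkin's formula, $\exp\cW_{s'-\tau}(J,h_\tau^\sB)$, stopped at $\Theta$, is a martingale up to a factor $1+\text{negligible}$.

For real $J$ it is positive, and this gives the inequality in (1). The bound on $\omega$ follows by taking $J=\pm\one_a/\sigma$, for which $\mathcal Y\prec1$. For imaginary $J$, Lemma \ref{lem:trunc}(2) gives $\operatorname{Re}\cW\le1$, also just after the jump at $\Theta$. So the martingale is bounded, and (2) follows.
\end{proof}

\subsection{Stability of the fan}

\begin{proposition}\label{prop:good}
W.o.p.\ all times in $[s_0,N^2]$ are good.
\end{proposition}

\begin{proof}
The condition \eqref{eq:S} holds w.o.p.\ by Proposition \ref{prop:slope}. We have $p(a/\tau)=p(z)-B^{-1}y/\tau+O_\prec(1/\tau+\e)$ on $\mathsf T_\tau$. For $\tau\in[s_0,2s_0]$, Propositions \ref{prop:lln} and \ref{prop:energy} therefore give, w.o.p.,
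\begin{equation}\label{eq:init}
\nabla(x_\tau-\bar x_\tau)\prec\sigma s_0\ \text{ on }\mathsf T_\tau,\qquad\operatorname{osc}(g^z_\tau;\mathsf T_\tau)\prec s_0^{-1/2}+\sigma s_0^{3/2}\lesssim\mu^2.
\end{equation}
So these times are good.

Fix a mesh time $\tau\ge2s_0$, a direction $z\in\mathcal Z$ with $\tau z\in\cC_\tau$, and a grid ending at $\tau_l=\tau$. For $i<l$ we have $\mathsf T_{\tau_i}\subset\cC_{\tau_i}$, because $\tau_i/(K\Lambda)\gg\Lambda^5\sqrt{\tau_i}$. On $\{\Theta\ge\tau\}$, Lemmas \ref{lem:det} and \ref{lem:step} give, w.o.p.,
\[
g^z_{\tau_i}=P_{\tau_i,\tau_{i-1}}g^z_{\tau_{i-1}}+O_\prec(\mu^2)\qquad\text{on }\mathsf I_{\tau_i}\cap\cC_{\tau_i}.
\]
For $a\in B(\tau z,\sqrt\tau)$, the kernel $P_{\tau,\tau_i}(a,\cdot)$ has negligible mass outside $\mathsf I_{\tau_i}$. Summing the recursion and using \eqref{eq:init}, we find that the oscillation in \eqref{eq:good} is $\prec K\mu^2$. Hence it is at most $\mu/2$.

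Before the next mesh time, the heights move by at most $\e\Lambda^2$. The set in \eqref{eq:good} moves by $O(1)$, and $\nabla g^z\prec\e^{1/12}+1/s_0\ll\mu$ near it. So \eqref{eq:good} holds until the next mesh time. A union bound over $\tau$ and $z$ completes the proof.
\end{proof}

\subsection{Linearization}
From now on $z=z_0$ and $\delta_\tau=x_\tau-\EE x_\tau$. Fix a grid. Let $\omega_i$ be the variable $\omega$ of its $i$th step, set to zero outside $\mathsf I_{\tau_i}$.

\begin{proposition}\label{prop:lin}
Let $\tau_l\asymp N$. Let $f$ have zero sum, $\|f\|_1\lesssim1$, and support within $O(\sqrt N)$ of $\tau_lz$. Then, w.o.p.,
\[
\langle f,\delta_{\tau_l}\rangle=\sum_{1\le i\le l}\langle P^*_{\tau_l,\tau_i}f,\omega_i\rangle+O_\prec(\sigma K^{-2}).
\]
\end{proposition}

\begin{proof}
Let $\Omega$ be an event of overwhelming probability on which $\Theta=\infty$, \eqref{eq:init} holds, $\omega_i\prec\sigma$ for all $i$, and all relevant heights are polynomially bounded. Heights are dominated by Poisson variables, so $\Omega^c$ contributes negligibly to their moments. In particular, the segment between $h^\sB_{\tau_i}$ and its mean satisfies the hypotheses of Lemma \ref{lem:det} on $\Omega$.

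Put $W_i(a)=\exp(|a-\tau_iz|/\sqrt{\tau_i})$ and $o_i=\lfloor\tau_iz\rfloor$. Let $\Delta_i$ be the supremum of $|\delta_{\tau_i}(a)-\delta_{\tau_i}(o_i)|/W_i(a)$ over $\Omega$ and over $a\in\mathsf T_{\tau_i}$. Sites outside $\mathsf I_{\tau_i}$ contribute negligibly to $\Delta_i$, and we omit negligible terms below. By \eqref{eq:init}, $\Delta_0\prec\sigma s_0^{3/2}$.

By \eqref{eq:det2}, on $\Omega$ and on $\mathsf I_{\tau_i}$,
\[
\delta_{\tau_i}=P_{\tau_i,\tau_{i-1}}\delta_{\tau_{i-1}}+\omega_i+e_i+d_i,\qquad e_i\prec\mu\Delta_{i-1}W_i,
\]
where $d_i=\Psi(\EE h^\sB_{\tau_{i-1}})-\EE h_{\tau_i}$ is deterministic. Taking expectations gives $d_i=-\EE[\omega_i+e_i;\Omega]$. Lemma \ref{lem:step}(2) with $J=\mathrm i\sigma\one_a$ shows that $\EE[\omega_i(a);\Omega]\prec\sigma\e$. Hence $e_i+d_i\prec(\mu\Delta_{i-1}+\sigma\e)W_i$.

The Gaussian formula for $P$ gives, for $i\le j$,
\[
\sum_b|P_{\tau_j,\tau_i}(a,b)-P_{\tau_j,\tau_i}(o_j,b)|\,W_i(b)\lesssim\sqrt{\tau_i/\tau_j}\;W_j(a).
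\]
Iterating the recursion, we get
\[
\Delta_j\prec\sqrt{\tau_0/\tau_j}\,\Delta_0+\sum_{1\le i\le j}\sqrt{\tau_i/\tau_j}\,(\sigma+\mu\Delta_{i-1}).
\]
Now $\sum_{i\le j}\sqrt{\tau_i/\tau_j}\lesssim K$, and $\mu K=K^{-3}$. So induction gives $\Delta_j\prec\sigma(K+s_0^2/\sqrt{\tau_j})$. In $\langle f,\delta_{\tau_l}\rangle$, the initial term and the terms $e_i+d_i$ therefore contribute $O_\prec(\sigma s_0^2/\sqrt N+\sigma\mu K^2)=O_\prec(\sigma K^{-2})$.
\end{proof}

\subsection{Identifying the additive stochastic heat equation}

\begin{proof}[Proof of Theorem \ref{main}]
Consider $X=\sigma^{-1}\sum_j\langle f^{(j)},\delta_{\tau^{(j)}}\rangle$, a finite sum of terms as in Proposition \ref{prop:lin}. Suppose that distinct times among the $\tau^{(j)}$ have ratio at least $1+1/K$. Choose a grid containing them, and put
\[
t_i=\tau_i-\tau_{i-1},\qquad f_i=\sum_{j:\tau^{(j)}\ge\tau_i}P^*_{\tau^{(j)},\tau_i}f^{(j)},\qquad\mathsf V=v\sum_i\int_0^{t_i}\|G_s^*f_i\|_2^2\,ds.
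\]

\emph{Gaussian approximation.} The mass of $P_{\tau_l,\tau_i}(a,\cdot)$ in a ball of radius $\Lambda^5\ell_{t_i}$ is $\prec(1+l-i)^{-1}+K^{-1}$. Hence $\sum_i\mathsf N_{t_i}(f_i)\prec1$ and $\mathsf V\prec1$. Use Proposition \ref{prop:lin}, and apply Lemmas \ref{lem:step} and \ref{lem:trunc}(2) to one step at a time, starting from the last. We obtain
\begin{align}
\EE e^{\mathrm i\vartheta X}&=e^{-\vartheta^2\mathsf V/2}+O_\prec(K^{-1/2}),&&|\vartheta|\le1,\label{eq:cf}\\
\EE[e^{\vartheta X};\Omega]&\lesssim\exp\big(\vartheta^2(\mathsf V+\Lambda^CK^{-1/2})\big),&&|\vartheta|\le K^{1/2},\label{eq:lap}
\end{align}
where $\Omega$ has overwhelming probability. By \eqref{eq:lap}, $X\prec1$ w.o.p., so $\EE X^4\prec1$. Expanding \eqref{eq:cf} at $\vartheta=K^{-1/8}$ gives $\EE X^2=\mathsf V+O_\prec(K^{-1/4})$.

\emph{The variance.} Use the coordinates $a=\tau(z+\eta/\sqrt N)$, $t=-N/\tau$ and $b=r(z+\eta'/\sqrt N)$, $t'=-N/r$. In them,
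\begin{equation}\label{eq:heat}
P_{\tau,r}(a,b)=Nr^{-2}\,\mathsf p_{t-t'}(\eta-\eta'),\qquad dt'=Nr^{-2}dr,
\end{equation}
and $Nr^{-2}$ is also the area of a lattice cell. Write $\mathsf V$ as an integral over $r=\tau_i-s$, and polarize it.

Take two terms that discretize zero-mass measures $f$ and $\tilde f$, at fixed times $t$ and $\tilde t$. They are either smooth, or sums of point masses with disjoint supports. By Lemma \ref{lem:G} and \eqref{eq:heat}, the integrand in the variable $t'$ converges to $v\langle\mathsf p_{t-t'}*f,\mathsf p_{\tilde t-t'}*\tilde f\rangle$ for $t'<\min(t,\tilde t)$.

The integrand in the variable $r$ is $O(1/N)$ throughout. For small $r/N$ this holds because $G_s^*$ contracts $\ell^2$ and the zero sums give $\|P^*_{\tau,r}f\|_2^2\lesssim1/N$. For the other $r$ it holds by smoothness, or by the off-diagonal decay of $G$ and $P$ in the case of point masses. By dominated convergence, the limiting covariance is
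\[
v\int_{-\infty}^{\min(t,\tilde t)}\langle\mathsf p_{t-t'}*f,\mathsf p_{\tilde t-t'}*\tilde f\rangle\,dt'=\frac v{4\pi\sqrt{\det D}}\iint\mathcal G_{|t-\tilde t|}(\eta-\eta')\,f(d\eta)\tilde f(d\eta').
\]
Since $v/\sqrt{\det D}=\sqrt{(1-uw)/uw}$, this proves (1). Together with \eqref{eq:cf}, it proves convergence of the finite-dimensional distributions in (2).

\emph{Tightness.} Let $f$ be smooth. Take $X=H_N(\tilde t,f)-H_N(t,f)$, with $t,\tilde t$ in a fixed compact subset of $(-\infty,0)$ and $|\tilde t-t|\ge C/K$. The steps between the two times contribute $O(|\tilde t-t|)$ to $\mathsf V$. By \eqref{eq:heat}, the earlier steps contribute $O(|\tilde t-t|^2+K^2/N)$. So \eqref{eq:lap} with $\vartheta=\pm|\tilde t-t|^{-1/8}$ gives
\[
\EE\big[\exp(|X|/|\tilde t-t|^{1/8});\Omega\big]\lesssim1.
\]
Kolmogorov's criterion then gives a uniform modulus of continuity on a set of times with spacing $C/K$. The same bound shows that, w.o.p., $X\prec K^{-1/8}$ simultaneously for all pairs of mesh times with $C/K\le|\tilde t-t|\le3C/K$. Between consecutive mesh times, $H_N(\cdot,f)$ changes by $O_\prec(\sigma)$. These three bounds give tightness in the uniform topology, which completes the proof of (2).
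\end{proof}

\end{document}
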